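\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\supp}{\operatorname{supp}}

\title[Strichartz estimates in pinched negative curvature]
{Schr\"odinger equation on manifolds\\ of pinched negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Schr\"odinger equation on a complete simply connected manifold whose sectional curvature lies between two negative constants. We assume no symmetry, no structure at infinity and no bound on the derivatives of the curvature. We prove Strichartz estimates without loss on bounded time intervals, for the whole triangle of exponents found by Anker and Pierfelice on hyperbolic space, endpoint included. The $L^2$ theory of NLS follows. Examples with curvature arbitrarily close to $-1$ show that the time interval must be bounded, even at high frequency. They also show that the constants must depend on the lower curvature bound, and that no uniform $L^1\to L^\infty$ estimate is available in dimension $n\ge3$.
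\end{abstract}

\maketitle

\section{Introduction}

Consider the linear Schr\"odinger equation
\begin{equation}\label{LS}
i\partial_tu+\Delta u=F,\qquad u(0)=f
\end{equation}
on a complete Riemannian manifold $M$ of dimension $n\ge2$. Its nonlinear perturbations are usually studied by means of the \emph{Strichartz estimates}
\begin{equation}\label{Str}
\|u\|_{L^p(I;L^q)}\le C\,\bigl\{\|f\|_{L^2}+\|F\|_{L^{\tilde p'}(I;L^{\tilde q'})}\bigr\}.
\end{equation}
On $\mathbb R^n$ they hold with $I=\mathbb R$ for all \emph{sharp} pairs, that is, when $\frac2p+\frac nq=\frac n2$, $p\ge2$, $q<\infty$ \cite{KT}. On a closed manifold they hold in general only with a loss of derivatives \cite{BGT}.

The real hyperbolic space $\mathbb H^n$ was treated by Anker and Pierfelice \cite{AP} and, independently, by Ionescu and Staffilani \cite{IS}. According to \cite[Theorem 3.6]{AP}, \eqref{Str} holds there with $I=\mathbb R$ for all pairs in the triangle
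\[
T_n=\bigl\{(\tfrac1p,\tfrac1q)\in(0,\tfrac12]\times(0,\tfrac12)\bigm|\tfrac2p+\tfrac nq\ge\tfrac n2\bigr\}\cup\{(0,\tfrac12)\}.
\]
The proof rests on an explicit formula for the Schr\"odinger kernel.

The extensions of this result need either a large isometry group or a model at infinity. The first group includes Damek--Ricci spaces \cite{APV} and symmetric spaces \cite{AMPVZ}. The second consists of asymptotically hyperbolic manifolds \cite{Bo,BGH,Ch,HSTZ}. Without such a structure, the best result we know of is due to Huang, Sogge, Tao and Zhang \cite{HSTZ}. They assume nonpositive curvature and bounded geometry, so that all derivatives of the curvature are bounded. At frequency $\lambda$ they obtain estimates without loss on intervals of length $\lambda^{-1}\log\lambda$. On a unit interval this leaves a loss of $1/p$ derivatives, up to a logarithm.

Our main result (Theorem \ref{main}) removes this loss on simply connected manifolds of pinched negative curvature, and needs no further hypothesis.

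\begin{quote}
\textbf{Strichartz estimate.}
\textit{Let $M$ be complete and simply connected, with sectional curvature $-b^2\le K\le-a^2<0$. Then \eqref{Str} holds on every bounded interval $I\ni0$, for all $(\frac1p,\frac1q)$ and $(\frac1{\tilde p},\frac1{\tilde q})$ in $T_n$. The constant depends only on $n$, $a$, $b$, $|I|$ and the exponents.}
\end{quote}

It implies well--posedness for NLS in $L^2$ (Corollary \ref{NLS}). Our estimate is local in time, whereas that of \cite{AP} is global. This cannot be helped, as our second result shows (Proposition \ref{example} and Corollary \ref{sharp}).

\begin{quote}
\textbf{Optimality.}
\textit{There are manifolds as above, with $K$ arbitrarily close to $-1$, which carry $L^2$ eigenfunctions of arbitrarily high frequency. As a consequence, \eqref{Str} fails for $I=\mathbb R$ and its constant cannot be independent of $b$. If $n\ge3$, the curvature bounds do not control $\|e^{it\Delta}\|_{L^1\to L^\infty}$.}
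\end{quote}

Thus the proof cannot go through a dispersive estimate for $e^{it\Delta}$ itself. In unit time a wave of frequency $\lambda$ travels a distance $\lambda$, and a metric which merely has bounded curvature can scatter it at every step. We show that, over a unit distance, the amplitude for a jump of $L$ wave packet widths is $O(L^{-2})$. Macroscopic jumps therefore have amplitude $O(\lambda^{-1})$, which is exactly what can be afforded $\lambda$ times. Once the large jumps are removed, a wave going from $y$ to $x$ must stay in a thin tube around the geodesic joining them. A convexity identity shows that it leaks out of this tube at a definite rate.

Several ingredients are borrowed. Wave packets and the smoothing of coefficients at scale $\lambda^{-1/2}$ come from Smith \cite{Sm} and Tataru \cite{Ta}; see also \cite{ST}, and \cite{CS} for the wave equation with bounded curvature. The insertion of cutoffs along trajectories over logarithmic times is inspired by \cite{NZ,BGH}. The convexity identity is a Morawetz identity, as in \cite{IS}. Lemma \ref{trunc} is an elementary quantitative case of the approximation of quasi--local operators \cite{SpT}.

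\section{Manifolds of pinched negative curvature}

From now on $(M,g)$ is smooth, complete and simply connected, with $-b^2\le K\le-a^2<0$. Implicit constants depend only on $n,a,b$, on the exponents and on the auxiliary choices made below.

We smooth $g$ by the Ricci flow. Shi \cite{Sh} constructs a complete solution $g(\sigma)$ on an interval $[0,\sigma_0(n,b)]$, with $|\nabla^j\mathrm{Rm}|\lesssim_j\sigma^{-j/2}$. Kapovitch \cite{Ka} shows that the upper and lower bounds of the sectional curvature move by $O(\sigma)$. Put $g_\mu=g(\mu^{-2})$, $g_\infty=g$, $P_\mu=-\Delta_{g_\mu}$ and $a_0=a/2$. For large $\mu$,
\begin{equation}\label{shi}
-2b^2\le K(g_\mu)\le-a_0^2,\qquad|\nabla^j\mathrm{Rm}(g_\mu)|\lesssim_j\mu^j .
\end{equation}
Let $\nabla_\nu$ be the connection of $g_\nu$. Integrating the flow equation gives, for $\nu\le\mu\le\mu'\le2\mu$,
\begin{equation}\label{diff}
|g_\mu-g_\nu|\lesssim\nu^{-2},\quad|\nabla_\mu-\nabla_\nu|\lesssim\nu^{-1},\quad
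|\nabla_\nu^j(g_{\mu'}-g_\mu)|\lesssim_j\mu^{j-2}.
\end{equation}
In nonpositive curvature the heat kernel is at most $(4\pi t)^{-n/2}$. Hence the usual Sobolev and Bernstein inequalities hold uniformly for all these metrics.

Let $\rho$ be the distance to a complete geodesic $\Gamma$, for the metric $g_\mu$. By Riccati comparison,
\begin{equation}\label{hess}
\Hess\rho\ge a_0\tanh(a_0\rho)\,(g_\mu-d\rho^2),\qquad
\Hess\sinh(a_0\rho)\ge a_0^2\sinh(a_0\rho)\,g_\mu .
\end{equation}
Moreover, for $\rho\le1$,
\begin{equation}\label{lap}
\Delta(\rho^2/2)=n-1+\mathcal E,\qquad|\mathcal E|\lesssim\rho^2,\qquad|\nabla\mathcal E|\lesssim\rho+\mu\rho^2 .
\end{equation}
Indeed, take a parallel frame along $\sigma\mapsto\exp_{\Gamma(t)}(\sigma y)$, $y\perp\Gamma$. Then $\Hess(\rho^2/2)=Y'(1)Y(1)^{-1}$, where $Y''+\mathcal RY=0$ and $Y(0)$, $Y'(0)$ are the projections onto the tangent and normal spaces of $\Gamma$. The matrix $\mathcal R$ is $O(|y|^2)$ and its first derivatives in $(t,y)$ are $O(|y|+\mu|y|^2)$.

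Fix a sharp pair $(p,q)$ with $q>2$, and a large dyadic frequency $\lambda$. A \emph{cutoff} is a real function $\varphi\in C_c^\infty((0,\infty))$, and $\varphi_\mu=\varphi(P_\mu/\lambda^2)$. All estimates are uniform over bounded sets of cutoffs. For an interval $J\subset[0,1]$, let $\mathbf S(\mu,J)$ denote the estimate
\[
\Bigl\|\int_{t'\in J,\ t'<t}e^{-i(t-t')P_\mu}\varphi_\mu F(t')\,dt'\Bigr\|_{L^p(J;L^q)}\lesssim\|F\|_{L^{p'}(J;L^{q'})}.
\]
By polarization it is enough to consider $\varphi=\psi^2$. By the $TT^*$ argument, it implies that $e^{-itP_\mu}\psi_\mu$ is bounded from $L^2$ to $L^p(J;L^q)$.

\begin{lemma}\label{transfer}
Let $\lambda^{1/2}\le\nu\le\mu\le\infty$.

{\rm(a)} The operator $\varphi_\mu-\varphi_\nu$ has norm $O(\nu^{-2})$ on $L^2$, and $O(\lambda\nu^{-2})$ from $L^2$ to $L^q$ and from $L^{q'}$ to $L^2$.

{\rm(b)} Let $\tilde\varphi=1$ on $\supp\varphi$, and let $i\partial_tu=P_\mu u+\varphi_\mu F$ with $u=\tilde\varphi_\mu u$. Then $\tilde u=\tilde\varphi_\nu u$ solves $i\partial_t\tilde u=P_\nu\tilde u+\varphi_\nu F+H$, where $H$ is spectrally localized for $P_\nu/\lambda^2$ in $\supp\tilde\varphi$ and
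\[
\|H\|_2\lesssim\lambda^2\nu^{-2}\|u\|_2+\lambda\nu^{-2}\|F\|_{q'},\qquad\|u-\tilde u\|_q\lesssim\lambda\nu^{-2}\|u\|_2 .
\]

{\rm(c)} If $|J|\lesssim\nu^2\lambda^{-2}$, then $\mathbf S(\nu,J)$ implies $\mathbf S(\mu,J)$.
\end{lemma}

\begin{proof}
The two volume forms, and the two Dirichlet forms, agree up to a relative error $O(\nu^{-2})$. Hence
\begin{equation}\label{forms}
|\langle(P_\mu-P_\nu)u,v\rangle_{g_\nu}|\lesssim\nu^{-2}\bigl(\|P_\mu u\|_2\|v\|_2+\|\nabla u\|_2\|\nabla v\|_2\bigr).
\end{equation}
The resolvent identity and the Helffer--Sj\"ostrand formula then bound $\varphi_\mu-\varphi_\nu$ by $\nu^{-2}$ on $L^2$, and by $\lambda\nu^{-2}$ from $L^2$ to $H^1\subset L^q$. Duality completes (a). Part (b) follows from (a) and \eqref{forms}, since
\[
H=\tilde\varphi_\nu(P_\mu-P_\nu)u+\tilde\varphi_\nu(\varphi_\mu-\varphi_\nu)F .
\]
For (c), first use (b) with $F=0$ and Duhamel's formula. This gives the homogeneous estimate for $P_\mu$. By duality, the retarded solution satisfies $\|u\|_{L^\infty L^2}\lesssim\|F\|_{L^{p'}L^{q'}}$. So $H$ is bounded in $L^1(J;L^2)$, and (b) yields $\mathbf S(\mu,J)$.
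\end{proof}

\section{Wave packets on $M$}

Set $\eps=\lambda^{-1/2}$ and $\bar g=g_{1/\eps}$. Fix $\mu$ with $\eps^{-1}\le\mu\le\lambda$, and write
\[
P=P_\mu,\quad U(s)=e^{-isP/\lambda},\quad R=\eps\mu,\quad\omega(L)=L^{-2}(1+L/R)^{-N}.
\]
Estimates involving $\omega$ hold for every $N$. In this section $L^2=L^2(M,g_\mu)$. The strict negativity of the curvature is not used yet. When $\mu=1/\eps$, we only need a complete simply connected $\bar g$ with $K\le0$ and $|\nabla^j\mathrm{Rm}|\lesssim_j\eps^{-j}$.

The phase space is $Z=TM$, with points $z=(x,\xi)$ and projection $\pi z=x$. We equip it with the Sasaki distance $D$ of $\bar g$ and the measure $dz=(2\pi)^{-n}\eps^{-2n}dx\,d\xi$. Let $\Phi_s$ be the geodesic flow of $\bar g$ with velocity $2\xi$. It preserves $dz$ and $|\xi|$. Its generator is $X=2\xi\cdot\nabla^H$, where $\nabla^H$ is the horizontal derivative. For bounded $s$ and $|\xi|$, it is uniformly bi--Lipschitz, by the Jacobi equation. By \eqref{diff}, it is then within $O(\eps)$ of the geodesic flow of $g_\mu$.

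Choose a smooth real radial function $\chi$, supported in the unit ball, with $\int\chi^2=1$. Let $\vartheta=dv_{g_\mu}/dv_{\bar g}$. Using the exponential map of $\bar g$, define
\[
u_x(v)=(\vartheta^{1/2}u)(\exp_x\eps v),\qquad
Vu(x,\xi)=\eps^{n/2}\int_{T_xM}e^{-iv\cdot\xi/\eps}\chi(v)\,u_x(v)\,dv .
\]
By Plancherel's theorem and the invariance of the Liouville measure, $V:L^2\to L^2(Z)$ is an isometry. We write $V_c$ for the same transform with $\chi$ replaced by a function $c(x,v)$.

\begin{lemma}\label{ell}
Let $\Sigma\subset(0,\infty)$ be a compact interval and $\cA=\{|\xi|^2\in\Sigma\}$.

{\rm(a)} If $\supp\varphi$ lies in the interior of $\Sigma$, then $\|\one_{\cA^c}V\varphi_\mu\|\lesssim\eps^2$. If instead $\varphi=1$ near $\Sigma$, then $\|(1-\varphi_\mu)V^*\one_{\cA}\|\lesssim\eps^2$.

{\rm(b)} In the first case, assume $\mu\le\lambda^{3/4}$. Then $\|\one_{\cA^c}V\varphi_\mu\|=O(\lambda^{-\infty})$. Moreover $V\varphi_\mu\delta_y=G_y+O_{L^2}(\lambda^{-\infty})$, where $|G_y|\lesssim\eps^{-n/2}$ and $G_y$ is supported in
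\[
Z_y=\{z\in\cA\mid d(\pi z,y)\le2\eps\}.
\]
\end{lemma}

\begin{proof}
Assume first $\mu\le\lambda^{3/4}$. The metric $\mu^2g_\mu$ has bounded geometry. In its normal charts, $\varphi_\mu$ is a semiclassical pseudodifferential operator with parameter $\mu/\lambda\le\lambda^{-1/4}$. Its full symbol vanishes where $|\xi|^2\notin\supp\varphi$, and equals $1$ where $\varphi=1$ near $|\xi|^2$. The remainder is $O(\lambda^{-\infty})$ from $L^1$ or $L^2$ to $L^2$. (See \cite[Proposition 2.1]{BGT}; finite propagation speed makes the statement local, hence uniform.)

The transform $V$ is a windowed Fourier transform in charts which are smooth at scale $1/\mu$. Nonstationary phase thus gives (a) with errors $O(\lambda^{-\infty})$. It also gives (b), because the main part of $\varphi_\mu\delta_y$ is $O(\lambda^n(1+\lambda d(\cdot,y))^{-N})$ and so is bounded in $L^1$.

For general $\mu$, replace $\varphi_\mu$ by $\varphi_{1/\eps}$ and $\vartheta$ by $1$. By Lemma \ref{transfer}(a) the error is $O(\eps^2)$.
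\end{proof}

Call a compactly supported function $c(v)$ a \emph{coefficient} if it is bounded in the Zygmund class $C^2_*$ and its $C^j$ norms are $O(R^{j-2})$ for $j\ge3$. Equivalently, $c$ is bounded and its part of frequency $\ge L$ is $O(\omega(L))$ in $L^\infty$, for all $L\ge1$. This class is stable under products and smooth functions. It is also stable under $\eps\partial_v$, because $\eps R\le1$.

\begin{lemma}\label{transport}
If $u(s)=U(s)u_0$, then
\begin{equation}\label{tr}
(\partial_s+X-i\eps^{-2}|\xi|^2)\,Vu=\sum_{|\alpha|\le2}\xi^\alpha V_{c_\alpha}u,
\end{equation}
where the $c_\alpha(x,\cdot)$ are coefficients supported in $|v|\le1$, uniformly in $x$.
\end{lemma}

\begin{proof}
Work in the chart $v\mapsto\exp_x\eps v$. There $\eps^{-2}\bar g=\delta+\eps^2O_{C^\infty}(1)$. By \eqref{diff}, $\eps^{-2}g_\mu=\delta+\eps^2h$, where $h$ is locally a coefficient. The Jacobi equation also gives
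\[
\eps\nabla^Hu_x=(I+\eps^2O_{C^\infty}(1))\,\partial_vu_x .
\]
Under the Fourier transform $\xi$ corresponds to $-i\eps\partial_v$, and $\nabla^H$ commutes with $\chi$. Modulo terms $(\eps\partial_v)^\alpha(c\,u_x)$ with $|\alpha|\le2$, the three terms on the left of \eqref{tr} thus correspond to
\[
i\chi\Delta_vu_x,\qquad-2i\,\partial_v\cdot(\chi\,\partial_vu_x),\qquad i\Delta_v(\chi u_x).
\]
Their sum is $i(\Delta_v\chi)u_x$.
\end{proof}

\begin{prop}\label{quasi}
Let $|s|\lesssim1$, $0<\ell\le1$ and $Y,Y'\subset Z$, with $|\xi|\lesssim1$ on $Y'$. If $D(\Phi_sY,Y')\ge\ell$, then
\[
\|\one_{Y'}VU(s)V^*\one_Y\|\lesssim\omega(\ell/\eps).
\]
\end{prop}

\begin{proof}
We first check that, for a coefficient $c$ supported in $|v|\le1$,
\begin{equation}\label{q0}
\|\one_{Y'}V_cV^*\one_Y\|\lesssim\min\{1,\omega(\ell/\eps)\}\quad\text{if }D(Y,Y')\ge\ell .
\end{equation}
Take a smooth radial $\chi_1$, equal to $1$ on the unit ball and supported in $|v|\le2$. Then $V_c$ is $V_{\chi_1}$ followed by a convolution in each fibre with the Fourier transform of $c$. This convolution obeys \eqref{q0}, by the definition of a coefficient.

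The kernel of $V_{\chi_1}V^*$ vanishes unless $d(x,x')\le3\eps$. In that case the change of chart is an isometry up to $\eps^2O_{C^\infty}(1)$. Integration by parts then bounds the kernel by $(1+D(z,z')/\eps)^{-N}$ when $|\xi'|\lesssim1$. Schur's test shows that $V_{\chi_1}V^*$ obeys \eqref{q0} as well. To compose the two bounds, split at the $\ell/2$--neighbourhood of $Y'$.

Now let $s>0$ and $G(\sigma)=VU(\sigma)V^*G_0$, where $G_0$ has norm $1$ and is supported in $Y$. Let $Y_r$ be the $r$--neighbourhood of $\Phi_{-s}Y'$. For $r\le c\ell$ it is at distance $\gtrsim\ell$ from $Y$. Put $n(r,\sigma)=\|\one_{\Phi_\sigma Y_r}G(\sigma)\|\le1$.

Integrate \eqref{tr} along the flow, write $u=V^*G$, and split $G(\sigma')$ into its parts inside and outside $\Phi_{\sigma'}Y_{r+r'}$. By \eqref{q0},
\[
n(r,\sigma)\le C\omega(\ell/\eps)+C\int_0^\sigma\bigl\{n(r+r',\sigma')+\omega(r'/\eps)\bigr\}\,d\sigma'\qquad(r+r'\le c\ell).
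\]
Iterate, starting from $r=0$ and taking $r'=c\ell/(2j^2)$ at step $j$. This gives
\[
n(0,s)\lesssim\omega(\ell/\eps)\sum_j\frac{C^jj^{2N+4}}{j!}\lesssim\omega(\ell/\eps).\qedhere
\]
\end{proof}

Fix an annulus $\cA$ as in Lemma \ref{ell} and a step $\tau\in[\frac12,2]$. Set
\[
\Phi=\Phi_\tau,\qquad B=\one_{\cA}VU(\tau)V^*\one_{\cA}.
\]
An \emph{$\ell$--chain} is a sequence $z_0,\dots,z_m$ in $\cA$ such that $D(z_{j+1},\Phi z_j)\le\ell$.

\begin{lemma}\label{trunc}
For $\eps\le\ell\le1$ there is an operator $B_\ell$ on $L^2(\cA)$ such that
\[
\|B-B_\ell\|\lesssim\omega(\ell/\eps)
\]
and $\one_{Y'}B_\ell\one_Y=0$ whenever $D(z',\Phi z)>\ell$ for all $z\in Y$, $z'\in Y'$. Moreover, if $w$ is a function on $\cA$ whose sup norm and Lipschitz constant are $O(\eps^{-1})$, then
\begin{equation}\label{comm}
\|wB-B\,(w\circ\Phi)\|\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
At scales $\le1$ the space $\cA$ is uniformly doubling. Partition it into cells $Q$ of diameter $\le\ell/3$. Colour them with boundedly many colours, so that distinct cells of one colour are more than $\ell$ apart. Let $B_\ell$ be the sum of the blocks $\one_{Q'}B\one_{\Phi^{-1}Q}$ with $D(Q,Q')\le\ell/3$.

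Fix the colours of $Q$ and $Q'$. The pairs retained in $B_\ell$ then form a partial matching. Label source and target cells so that matched cells, and only those, share a label. Select each label independently with probability $\frac12$. Let $Y'$ be the union of the selected target cells and $Y$ the union of the unselected source cells. Then $D(Y,Y')\ge\ell/3$, and the corresponding part of $B-B_\ell$ is $4\,\mathbb E[\one_{Y'}B\one_{\Phi^{-1}Y}]$. Proposition \ref{quasi} bounds it.

For \eqref{comm}, write $B=B_\eps+\sum(B_{2\ell}-B_\ell)+O(\eps^2)$, with $\ell/\eps$ dyadic. The term indexed by $\ell$ has norm $O(\eps^2/\ell^2)$ and boundedly many blocks in each row and column. On each block, $w$ and $w\circ\Phi$ are within $O(\ell/\eps)$ of the same constant. So this term contributes $O(\eps/\ell)$.
\end{proof}

We shall use the following consequence repeatedly. In $\one_{Y'}B_\ell^m\one_Y$ one may insert, after the $j$-th step, the indicator of any set containing the $j$-th point of every $\ell$--chain from $Y$ to $Y'$.

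\section{Escape from a geodesic}

We keep the previous notation and assume $\mu\le c_0\lambda$, where $c_0$ is a small constant chosen in Lemma \ref{virial}. Let $\Gamma$ be a complete geodesic of $g_\mu$ and $\rho$ the distance to $\Gamma$. Let $T\Gamma\subset Z$ be the set of vectors tangent to $\Gamma$, and put
\[
\cN(\ell)=\{z\in\cA\mid D(z,T\Gamma)\le\ell\}.
\]

\begin{lemma}\label{shadow}
There are $\ell_0>0$ and $\theta<1$ with the following property. If $z_0,\dots,z_m$ is an $\ell$--chain with $m\ge1$ and $\eps\le\ell\le\ell_0$, and if $\rho(\pi z_0),\rho(\pi z_m)\le h\lesssim1$, then
\[
D(z_j,T\Gamma)\lesssim\ell+h\,(\theta^j+\theta^{m-j})\qquad(0\le j\le m).
\]
\end{lemma}

\begin{proof}
Put $f_j=\sinh(a_0\rho(\pi z_j))$. At times $\pm\tau$, the $g_\mu$--geodesic through $z_j$ is within $O(\ell)$ of $\pi z_{j\pm1}$. Its speed is bounded below. By \eqref{hess},
\[
(2+2c)f_j\le(1+C\ell)(f_{j-1}+f_{j+1})+C\ell\qquad(0<j<m).
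\]
For small $\ell_0$, the discrete maximum principle gives $f_j\lesssim\ell+\theta^jf_0+\theta^{m-j}f_m$. Two consecutive positions then control the direction, since $\exp^{-1}$ is Lipschitz.
\end{proof}

Let $\kappa=\kappa_0\eps$, where $\kappa_0$ is a large constant. Let $\chi_0(\rho)$ be smooth, equal to $1$ for $\rho\le\frac12$ and to $0$ for $\rho\ge1$. Set
\[
r=\sqrt{\rho^2+\kappa^2},\qquad W=\chi_0(\rho)\,(r+\rho^2/2).
\]

\begin{lemma}\label{virial}
Let $u(s)=U(s)u_0$, where $\|u_0\|\le1$ and $u_0$ is spectrally localized for $P/\lambda^2$ in a fixed compact subset of $(0,\infty)$. If $\kappa_0$ is large and $c_0$ is small, then
\[
\frac{d^2}{ds^2}\int\eps^{-1}W|u|^2\ge c\,\|u_0\|^2-C\eps^{-1}\|\one_{\rho\ge1/4}\,u(s)\| .
\]
\end{lemma}

\begin{proof}
The left side equals $\eps^3\mathcal M$, where
\[
\mathcal M=4\int\Hess W(\nabla u,\nabla\bar u)+\int\nabla\Delta W\cdot\nabla|u|^2 .
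\]
Let $\beta=\rho/\sqrt r$ for $\rho\le\frac12$, extended as a constant beyond. Its Lipschitz constant is $O(\kappa^{-1/2})$. By \eqref{hess},
\[
\Hess W\ge c\kappa^{-1}\one_{\rho\le\kappa}\,d\rho^2+c\beta^2g_\mu-C\one_{\rho\ge1/2}\,g_\mu .
\]
By \eqref{lap}, $\Delta W=A_0+A_1$, where $A_0=\chi_0\,(\frac{n-1}r-\frac{\rho^2}{r^3})$ and
\[
|\Delta A_0|\lesssim\kappa^{-3},\qquad|\nabla A_1|\lesssim1+\mu\beta^2 .
\]
Integrating by parts once more in the term $A_0$, we obtain
\begin{align*}
\mathcal M\ge{}&\frac c\kappa\int_{\rho\le\kappa}|\partial_\rho u|^2+c\|\beta\nabla u\|^2-C(\kappa^{-3}+\lambda)\|u\|^2\\
&-C\mu\|\beta u\|\,\|\beta\nabla u\|-C\int_{\rho\ge1/2}|\nabla u|^2 .
\end{align*}
The last integral is $O(\lambda^2\|\one_{\rho\ge1/4}u\|)$, by integration by parts.

Take a cutoff with $\varphi_\mu u=u$. The Helffer--Sj\"ostrand formula gives $\|[\beta,\varphi_\mu]\|\lesssim\lambda^{-1}\kappa^{-1/2}$. Also $\|\varphi_\mu(\beta u)\|\lesssim\lambda^{-1}\|\nabla(\beta u)\|$. Hence
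\[
\lambda\|\beta u\|\lesssim\|\beta\nabla u\|+\kappa^{-1/2}\|u\| .
\]
For small $c_0$ this absorbs the term containing $\mu$. It also shows that the positive terms control $\lambda^2\|\beta u\|^2$, up to $O(\kappa^{-1}\|u\|^2)$.

On $\{\rho\ge\eps\}$ we have $\lambda^2\beta^2\gtrsim\kappa^{-1}\eps^{-2}$. Hardy's inequality along the rays normal to $\Gamma$ gives
\[
\int_{\rho\le\eps}|u|^2\lesssim\eps^2\int_{\rho\le2\eps}|\partial_\rho u|^2+\int_{\eps\le\rho\le2\eps}|u|^2 .
\]
So the positive terms control $\kappa^{-1}\eps^{-2}\|u\|^2=\kappa_0^2\kappa^{-3}\|u\|^2$. All constants so far are independent of $\kappa_0$. We conclude by fixing $\kappa_0$ large.
\end{proof}

\begin{lemma}\label{leak}
Let $L$ be large, $L\le\eps^{-1/2}$ and $\cN=\cN(L\eps)$. Then, for $m\ge1$,
\[
\|(\one_{\cN}B)^m\one_{\cN}\|^2\lesssim L/m+m^{-1/2}+L^{-3}+\eps .
\]
\end{lemma}

\begin{proof}
Write $U=U(\tau)$. Let $G_0$ have norm $1$ and support in $\cN$. Define
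\[
u_j=V^*G_j,\qquad G_{j+1}=\one_{\cN}VUu_j,\qquad E_j=\one_{\cN^c}VUu_j .
\]
Then $\|u_{j+1}\|\le\|G_{j+1}\|\le\|u_j\|$ and $\sum_j\|E_j\|^2\le1$.

By Lemma \ref{ell}, $u_j$ is spectrally localized up to $O(\eps^2)$. So there is a fixed larger annulus $\cA'$ such that $VU(s)u_j\in L^2(\cA')$ up to $O(\eps^2)$. For $0\le s\le4$, the set $\Phi_s\cN$ lies over $\{\rho\lesssim L\eps\}$. Proposition \ref{quasi} therefore gives
\begin{equation}\label{tail}
\|\one_{\rho\ge L'\eps}\,U(s)u_j\|\lesssim L'^{-2}\qquad(CL\le L'\le\eps^{-1}).
\end{equation}
For a large constant $C_1$, put
\[
w=\eps^{-1}\min\{r+\rho^2/2,\ C_1L\eps\},\qquad\Lamb\Lambda=U^*wU-w .
\]
Then $\|\Lambda\|\lesssim L$ and $w$ is $O(\eps^{-1})$--Lipschitz. By \eqref{tail}, replacing $\eps^{-1}W$ by $w$ changes its expectation in the state $U(s)u_j$ by $O(L^{-3})$. Take the second difference at times $0,\tau,2\tau$ in Lemma \ref{virial}, and use \eqref{tail} for the error term there. This gives
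\begin{equation}\label{gain}
\langle\Lambda Uu_j,Uu_j\rangle-\langle\Lambda u_j,u_j\rangle\ge c\|u_j\|^2-C(L^{-3}+\eps).
\end{equation}

It remains to compare $v=Uu_j$ with $u_{j+1}=v-e$, where $e=V^*E_j$. Regard $w$ as a function on $Z$ as well. Then $Vw-wV$ is bounded. Let $B'$ be the analogue of $B$ for $\cA'$. Using \eqref{comm}, we have, modulo $O(\|E_j\|+L\eps^2)$,
\[
\langle wUe,Uv\rangle\equiv\langle wB'E_j,VUv\rangle\equiv\langle(w\circ\Phi)E_j,Vv\rangle,
\qquad\langle we,v\rangle\equiv\langle wE_j,Vv\rangle .
\]
Now $Vv=G_{j+1}+E_j$, and these two functions have disjoint supports. So both right-hand sides are $O(L\|E_j\|^2)$. Since $\langle\Lambda e,e\rangle$ is $O(L\|E_j\|^2)$ too,
\[
|\langle\Lambda v,v\rangle-\langle\Lambda u_{j+1},u_{j+1}\rangle|\lesssim L\|E_j\|^2+\|E_j\|+\eps .
\]
Summing \eqref{gain} over $j<m$, we find
\[
m\|G_m\|^2\le\sum_{j<m}\|u_j\|^2\lesssim L+\sqrt m+m(L^{-3}+\eps).\qedhere
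\]
\end{proof}

The escape time $O(L)$ given by this lemma improves to $O(\log L)$.

\begin{prop}\label{decay}
Let $\ell=L\eps\le\ell_0$, with $L$ large. Let $Y,Y'\subset\cA$ lie over two balls of radius $O(\ell)$. Then
\[
\|\one_{Y'}B_\ell^m\one_Y\|\lesssim e^{-cm/\log L}\qquad(m\ge1).
\]
\end{prop}

\begin{proof}
Let $\Gamma$ pass through the two centres. By Lemma \ref{shadow}, every $\ell$--chain from $Y$ to $Y'$ stays in $\cN=\cN(C\ell)$. Let $k=\lceil C_2\log L\rceil$, with $C_2$ large. For $j\le3k$ we have $\|B_\ell^j\|\lesssim1$ and $\|B_\ell^j-B^j\|\lesssim kL^{-2}$. So it suffices to show that $\|\one_{\cN}B^{3k}\one_{\cN}\|\le\frac14$.

Put $\ell'=k^{2/3}\eps$. Up to $3k$ factors $B$ can be replaced by $B_{\ell'}$, or conversely, at a cost $O(k\cdot k^{-4/3})$. By Lemma \ref{shadow} and the choice of $C_2$, an $\ell'$--chain of length $3k$ from $\cN$ to $\cN$ lies in $\cN'=\cN(C\ell')$ for $k\le j\le2k$. Hence, by Lemma \ref{leak},
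\[
\|\one_{\cN}B^{3k}\one_{\cN}\|\lesssim\|(\one_{\cN'}B)^k\one_{\cN'}\|+k^{-1/3}\lesssim k^{-1/6}+\eps^{1/2}.
\]
This is small when $L$ is large.
\end{proof}

\section{Dispersive and Strichartz estimates on $M$}

Let $\psi$ be a cutoff supported in the interior of $\Sigma$. Denote by $K^\mu_t(x,y)$ the kernel of $e^{-itP_\mu}\psi_\mu^2$. We first prove dispersive estimates for metrics whose degree of smoothing is adapted to the time.

\begin{prop}\label{kernel}
{\rm(a)} If $\mu=\lambda^{1/2}$ and $0<|t|\le\lambda^{-1}$, then $|K_t^\mu(x,y)|\lesssim|t|^{-n/2}$.

{\rm(b)} Let $m$ be a large integer with $m\le\lambda^{1/8}$. If $\mu=m^2\lambda^{1/2}$ and $|\lambda t-m|\le1$, then $|K^\mu_t(x,y)|\lesssim_N\lambda^{n/2}m^{-N}$ for every $N$.
\end{prop}

\begin{proof}
We start with (b). Write $\lambda t=m\tau$. Here $R=m^2$ and $\mu\le\lambda^{3/4}$. Lemma \ref{ell}(b), applied at each step, gives
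\[
K_t^\mu(x,y)=\langle B^mG_y,G_x\rangle+O(\lambda^{-\infty}).
\]
Let $\Gamma$ pass through $x$ and $y$. Consider an $\ell$--chain of length $m$ from $Z_y$ to $Z_x$, with $\ell=L\eps\le\ell_0$. By Lemma \ref{shadow} it is within $O(\ell)$ of $T\Gamma$. Its velocity along $\Gamma$ changes by $O(\ell)$ at each step. So the distance $d(x,y)$ determines the initial and final velocities up to $O(m\ell)$. The possible initial points, and the possible final points, thus fill sets of measure $O(mL^n)$. On these sets, $G_y$ and $G_x$ have squared norm $O(\eps^{-n}mL^n)$.

Now let $\ell_*=m^3\eps$ and let $\ell$ run over its dyadic multiples below $\ell_0/2$. Then
\[
B^m=B_{\ell_*}^m+\sum_\ell(B_{2\ell}^m-B_\ell^m)+O(\lambda^{-\infty}).
\]
The term indexed by $\ell=L\eps$ has norm $O(m\,\omega(L))$, and $\omega(L)$ decays rapidly in $L$ because $L\ge R^{3/2}$. Applying Proposition \ref{decay} to the first term, we get
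\[
|K_t^\mu(x,y)|\lesssim\eps^{-n}\Bigl\{m^{3n+1}e^{-cm/\log m}+\sum_{L\ge m^3}m^2L^n\omega(L)\Bigr\}+O(\lambda^{-\infty}).
\]
This proves (b).

For (a), assume first $t=1/\lambda$. We argue in the same way with one step, $R=1$ and $\ell_*=\eps$. Since $\exp^{-1}$ is Lipschitz, the relevant sets have measure $O(L^n)$. So $|K_t^\mu|\lesssim\eps^{-n}\sum L^n\omega(L)\lesssim\lambda^{n/2}$. Only the hypotheses of Section 3 were used here.

If $t=s/\lambda$ with $0<s<1$, replace $\bar g$ by $s^{-2}\bar g$. The frequency becomes $\lambda'=s\lambda$ and the time becomes $1/\lambda'$. The curvature is still nonpositive, and $|\nabla^j\mathrm{Rm}|\lesssim s^{j+2}\lambda^{j/2}\le\lambda'^{\,j/2}$. For large $\lambda'$ the previous case gives $|K_t^\mu|\lesssim s^{-n}\lambda'^{\,n/2}=t^{-n/2}$. For bounded $\lambda'$, use the Bernstein bound $|K_t^\mu|\lesssim\lambda^n$. Negative times follow by conjugation.
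\end{proof}

\begin{theorem}\label{main}
Let $M$ be a complete simply connected manifold of dimension $n\ge2$, with $-b^2\le K\le-a^2<0$. Let $(\frac1p,\frac1q)$ and $(\frac1{\tilde p},\frac1{\tilde q})$ belong to $T_n$, and let $I\ni0$ be a bounded interval. Then the solutions of \eqref{LS} satisfy \eqref{Str}, with a constant depending only on $n,a,b,|I|$ and the exponents.
\end{theorem}

\begin{proof}
We work with the fixed sharp pair $(p,q)$ until the last step.

\smallskip\noindent\emph{Step 1: times of order $1/\lambda$.}
Let $J=[0,\lambda^{-1}]$. The theorem of Keel and Tao \cite{KT} says that an $L^2$ bound and an $L^1\to L^\infty$ bound $|t|^{-n/2}$ imply the homogeneous and retarded estimates for all sharp pairs. So Proposition \ref{kernel}(a) gives $\mathbf S(\lambda^{1/2},J)$. By Lemma \ref{transfer}(c), $\mathbf S(\mu,J)$ holds for all $\mu\ge\lambda^{1/2}$.

Put $S=L^p(J;L^q)$ and $T_j^\mu f=e^{-i(t+j/\lambda)P_\mu}\psi_\mu f$. These operators are uniformly bounded from $L^2$ to $S$. From now on $\mu=c_0\lambda$, $\tau=1$ and $T=T_0^\mu$.

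\smallskip\noindent\emph{Step 2: intermediate times.} We claim that
\begin{equation}\label{mid}
\|TU(m)T^*\|_{S^*\to S}\lesssim(1+m)^{-3}\qquad(0\le m\le\lambda^{1/8}).
\end{equation}
We may assume that $m$ is large. Let $\nu=m^2\lambda^{1/2}$. Lemma \ref{transfer}(a),(b), Duhamel's formula and Step 1 give
\[
\|T_j^\mu-T_j^\nu\|_{L^2\to S}\lesssim(1+j)\lambda\nu^{-2}\lesssim m^{-3}\qquad(j=0,m).
\]
The change of volume form in the adjoints costs only $O(\nu^{-2})$. So $TU(m)T^*=T_m^\nu(T_0^\nu)^*+O(m^{-3})$.

Interpolating Proposition \ref{kernel}(b) with the $L^2$ bound gives the $L^{q'}\to L^q$ bound $\lambda^{2/p}m^{-N}$. Since $|J|^{2/p}=\lambda^{-2/p}$, we get $\|T_m^\nu(T_0^\nu)^*\|\lesssim m^{-N}$. This proves \eqref{mid}.

\smallskip\noindent\emph{Step 3: removing the macroscopic jumps.}
Let $\tilde B=B_{\ell_0}$ and $A=TV^*$. By Lemmas \ref{ell}(a) and \ref{trunc},
\begin{equation}\label{step}
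\|\tilde B\|\le1+C/\lambda,\qquad\|VU(1)u-\tilde BVu\|\lesssim\lambda^{-1}\|u\|
\end{equation}
whenever $u$ is spectrally localized in $\supp\psi$. We claim that
\begin{equation}\label{sum}
\sum_{0\le m\le\lambda}\|A\tilde B^mA^*\|_{S^*\to S}\lesssim1 .
\end{equation}
For $m\le\lambda^{1/8}$, \eqref{step} gives $A\tilde B^mA^*=TU(m)T^*+O(m/\lambda)$, and \eqref{mid} applies.

Let $\lambda^{1/8}<m\le\lambda$. The kernel of $A\tilde B^mA^*$ is
\[
\langle\tilde B^mVU(-s')\psi_\mu\delta_y,\ VU(-s)\psi_\mu\delta_x\rangle,\qquad s,s'\in[0,1].
\]
The function $U(-s)\psi_\mu\delta_x$ has norm $O(\lambda^{n/2})$. Outside a ball of fixed radius about $x$, its norm is $O(\lambda^{-\infty})$. This follows from finite propagation speed, because the Fourier transform of $k\mapsto e^{isk^2/\lambda}\psi(k^2/\lambda^2)$ is negligible outside a fixed interval.

Proposition \ref{decay} with $\ell=\ell_0$ now shows that the kernel is $O(\lambda^{-\infty})$. At fixed $s,s'$ the operator is bounded on $L^2$. By interpolation it is $O(\lambda^{-\infty})$ from $L^{q'}$ to $L^q$, and \eqref{sum} follows.

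We deduce that
\begin{equation}\label{hom}
\sum_{0\le m\le\lambda}\|A\tilde B^mG\|_S^2\lesssim\|G\|^2 .
\end{equation}
To see this, take $F_j\in S^*$ for $0\le j\le\lambda$ and set $v_j=\sum_{i\ge j}(\tilde B^*)^{i-j}A^*F_i$. Then
\[
\|v_j\|^2\le(1+C/\lambda)\|v_{j+1}\|^2+2|\langle A\tilde B^*v_{j+1},F_j\rangle|+C\|F_j\|^2 .
\]
By the adjoint of \eqref{sum} and Young's inequality, the sum over $j$ of the middle terms is $O(\sum\|F_j\|^2)$. Hence $\|v_0\|^2\lesssim\sum\|F_j\|^2$, which is the dual of \eqref{hom}.

\smallskip\noindent\emph{Step 4: unit time.}
Let $F_j\in S^*$ be the restriction of $F$ to $J+j/\lambda$, translated back to $J$, for $0\le j<\lambda$. Put
\[
u_j=\sum_{i\le j}U(j-i)T^*F_i,\qquad\mathsf X^2=\sum_j\|Tu_j\|_S^2,\qquad\mathsf F^2=\sum_j\|F_j\|_{S^*}^2 .
\]
We have $u_j=U(1)u_{j-1}+T^*F_j$. Unitarity gives $\|u_j\|^2-\|u_{j-1}\|^2\le2|\langle Tu_j,F_j\rangle|$, so $\sup_j\|u_j\|^2\le2\mathsf X\mathsf F$. By \eqref{step},
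\[
Tu_j=AVu_j=\sum_{i\le j}A\tilde B^{j-i}(A^*F_i+e_i),\qquad\|e_i\|\lesssim\lambda^{-1}\|u_{i-1}\| .
\]
There are $\lambda$ errors $e_i$. So \eqref{sum} and \eqref{hom} give $\mathsf X\lesssim\mathsf F+(\mathsf X\mathsf F)^{1/2}$, that is, $\mathsf X\lesssim\mathsf F$.

On the $j$-th interval, the retarded integral is $Tu_j-TT^*F_j$ plus a local term covered by Step 1. Since $p'\le2\le p$, we obtain $\mathbf S(c_0\lambda,[0,1])$. Lemma \ref{transfer}(c) then yields $\mathbf S(\infty,[0,1])$, which is the dyadic estimate for the original metric.

\smallskip\noindent\emph{Step 5: summation over frequencies.}
Now let $P=-\Delta_g$ and $\Pi_\sigma=\sigma Pe^{-\sigma P}$. Let $\mathcal B(F,G)$ be the retarded form
\[
\mathcal B(F,G)=\iint_{0<t'<t<1}\langle e^{-i(t-t')P}F(t'),G(t)\rangle\,dt'\,dt .
\]
On the dyadic piece of frequency $\lambda$, the multiplier $\Pi_\sigma$ is $\min\{\sigma\lambda^2,(\sigma\lambda^2)^{-1}\}$ times a bounded family of cutoffs. Bounded frequencies are handled by Sobolev's inequality. So $(F,G)\mapsto\mathcal B(\Pi_\sigma F,G)$ is bounded on $L^{p'}L^{q'}$, uniformly in $\sigma$.

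By Stein's theorem for symmetric diffusion semigroups \cite{St},
\[
\Bigl\|\Bigl(\int_0^\infty|\Pi_\sigma f|^2\,\frac{d\sigma}\sigma\Bigr)^{1/2}\Bigr\|_{q'}\le C_q\|f\|_{q'} .
\]
The identity operator is a multiple of $\int_0^\infty\Pi_\sigma^3\,d\sigma/\sigma$. As $p',q'\le2$, the Cauchy--Schwarz and Minkowski inequalities give
\[
|\mathcal B(F,G)|\lesssim\int_0^\infty\|\Pi_\sigma F\|_{L^{p'}L^{q'}}\|\Pi_\sigma G\|_{L^{p'}L^{q'}}\frac{d\sigma}\sigma\lesssim\|F\|_{L^{p'}L^{q'}}\|G\|_{L^{p'}L^{q'}} .
\]
This is the retarded estimate on $[0,1]$ for two equal sharp pairs, including the double endpoint. The homogeneous estimate follows by $TT^*$.

For two different sharp pairs we have $\tilde p'<p$. The Christ--Kiselev lemma \cite{CK}, which allows one to restrict an $L^{\tilde p'}\to L^p$ integral operator to $t'<t$ in that case, gives the retarded estimate. The remaining pairs of $T_n$ follow from H\"older's inequality in time. Longer intervals are handled by subdivision, and negative times by conjugation.
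\end{proof}

\section{Well--posedness results for NLS on $M$}

Consider
\begin{equation}\label{nls}
i\partial_tu+\Delta u=F(u),\qquad u(0)=f .
\end{equation}
As in \cite{AP}, we assume $F(0)=0$ and
\[
|F(u)-F(v)|\le C\,|u-v|\,(|u|^{\gamma-1}+|v|^{\gamma-1}).
\]

\begin{corollary}\label{NLS}
Let $M$ be as in Theorem \ref{main}. If $1<\gamma<1+\frac4n$, then \eqref{nls} is locally well--posed in $L^2$. Its solutions are global if $\operatorname{Im}\{\bar uF(u)\}=0$. If $\gamma=1+\frac4n$, then \eqref{nls} is well--posed on any given bounded interval for sufficiently small $L^2$ data.
\end{corollary}

\begin{proof}
Let $(p,q)$ be the sharp pair with $q=\gamma+1$. Then $\delta=1-q/p$ is nonnegative, and vanishes only for $\gamma=1+\frac4n$. With norms taken in $L^p(I;L^q)$ on the right,
\[
\|F(u)-F(v)\|_{L^{p'}(I;L^{q'})}\lesssim|I|^\delta\bigl(\|u\|^{\gamma-1}+\|v\|^{\gamma-1}\bigr)\|u-v\| .
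\]
By Theorem \ref{main}, the Duhamel map is a contraction on a ball of $C(I;L^2)\cap L^p(I;L^q)$ as soon as $|I|^\delta\|f\|_2^{\gamma-1}$ is small. In the gauge invariant subcritical case, conservation of mass allows us to iterate.
\end{proof}

\section{Obstructions to global estimates on $M$}

The following construction is of Wigner--von Neumann type. For earlier examples of embedded eigenvalues on manifolds, see \cite{Ku}.

\begin{prop}\label{example}
Let $\delta>0$ be small and $k\ge k(\delta)$. There is a complete rotationally symmetric metric on $\mathbb R^n$ with $|K+1|\le C_n\delta$, and a function $e$ with $\|e\|_2=1$ and $-\Delta e=k^2e$, such that $|e|\ge c_\delta\,k^{n/2-1}$ on the ball of radius $c/k$ about the origin.
\end{prop}

\begin{proof}
Consider a metric $dr^2+h(r)^2g_{\mathbb S^{n-1}}$ and put $m=(n-1)h'/h$. Write a radial solution of $-\Delta u=k^2u$ as $u=\varrho\sin\phi$, $u'=k\varrho\cos\phi$. Then
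\[
\phi'=k+\tfrac m2\sin2\phi,\qquad\bigl(\log(\varrho^2h^{n-1})\bigr)'=-m\cos2\phi .
\]
For $r\le1$, take $h=\sinh r$ and let $u$ be the spherical function with $u(0)=1$. There $\varrho\lesssim(1+kr)^{-(n-1)/2}$, and $u\ge\frac12$ for $r\le c/k$.

For $r\ge1$, define $\phi$ and $h$ by solving the first equation with
\[
m=m_0+\delta k^{-1}\zeta(r)\cos2\phi,\qquad m_0=(n-1)\coth r .
\]
Here $0\le\zeta\le1$ is smooth, vanishes for $r\le1$ and equals $1$ for $r\ge2$. Then $m-m_0$ and $m'-m_0'$ are $O(\delta)$, and $|\log(h/\sinh r)|\le\delta r/k$. So the curvatures $-h''/h$ and $(1-h'^2)/h^2$ are $-1+O(\delta)$. Moreover
\[
\Bigl(\log\bigl[\varrho^2h^{n-1}(k+\tfrac{m_0}2\sin2\phi)\bigr]\Bigr)'=-\frac\delta k\,\zeta\cos^22\phi+O(k^{-2}+k^{-1}|m_0'|).
\]
Since $\phi'=k+O(1)$, we get $\varrho^2h^{n-1}\lesssim k^{1-n}e^{-c\delta r/k}$ for $r\ge1$. Hence $\|u\|_2^2\lesssim\delta^{-1}k^{2-n}$, and we take $e=u/\|u\|_2$.
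\end{proof}

\begin{corollary}\label{sharp}
{\rm(a)} For $p<\infty$, Theorem \ref{main} fails with $I=\mathbb R$. When $n\ge3$, the endpoint constant on these examples is at least $c_\delta|I|^{1/2}$, even for data of arbitrarily high frequency.

{\rm(b)} For a sharp pair with $p<\infty$, the constant in Theorem \ref{main} cannot be independent of $b$.

{\rm(c)} If $n\ge3$, there are $a,b$ for which no estimate $\|e^{it\Delta}\|_{L^1\to L^\infty}\le C(n,a,b)|t|^{-n/2}$ holds for $0<|t|\le1$.
\end{corollary}

\begin{proof}
The solution $e^{-itk^2}e$ has norm $|I|^{1/p}\|e\|_q$ in $L^p(I;L^q)$, and $\|e\|_{2n/(n-2)}\gtrsim c_\delta$. This proves (a).

Multiply one such metric by $\sigma^{-2}$, with $\sigma$ large. The curvature becomes close to $-\sigma^2$, and the constant on $[0,1]$ becomes $\gtrsim\sigma^{2/p}$. This proves (b).

For (c), let $P=-\Delta$. The endpoint estimate and the heat kernel bound give
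\begin{equation}\label{window}
\|\one_{[E,E+1]}(P)\|_{L^2\to L^\infty}^2\lesssim(1+E)^{(n-2)/2}.
\end{equation}
Take an even $\eta\in C_c^\infty((-1,1))$ with $\hat\eta\ge0$ and $\hat\eta(0)>0$, and let $t_0\ge1$. The kernel of $\int\eta(t/t_0)\,e^{it(k^2-P)}dt$ at $(0,0)$ is at least $t_0\hat\eta(0)|e(0)|^2\gtrsim_\delta t_0k^{n-2}$.

Split the integral smoothly into $|t|\le1$ and $|t|\ge\frac12$. By \eqref{window}, the first part contributes $O(k^{n-2})$, uniformly in $t_0$. Fix $t_0$ so large that this is less than half of the total. Then
\[
\sup_{1/2\le|t|\le t_0}\|e^{it\Delta}\|_{L^1\to L^\infty}\gtrsim_\delta k^{n-2},
\]
which is unbounded in $k$. Dividing the metric by $t_0$ brings these times into $[-1,1]$.
\end{proof}

\end{document}
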